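\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=3cm,left=2.3cm,right=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bb}{\mathfrak{b}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Modified KPZ fluctuations solve a fractional Burgers equation}
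\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nonlinear fluctuating hydrodynamics predicts a ``modified KPZ'' universality class for a conserved mode whose current is quadratic both in the mode itself and in a second, diffusive mode. We identify the limit process for a class of nearest-neighbour lattice gases with two conservation laws. With all rates kept fixed, their equilibrium fluctuations converge in the KPZ scaling to the energy solution of a scale-invariant Burgers equation with skew fractional dissipation of order $3/2$. We use the forward-backward martingale method of Gubinelli and Perkowski, together with a new Boltzmann--Gibbs principle which draws its dissipation from the second mode. The limit is not Gaussian, and its two-point function is neither the Pr\"ahofer--Spohn function nor a strictly stable density.
\end{abstract}

\section{Introduction}

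We show in this paper that the fractional stochastic Burgers equation on $\R$,
\begin{equation}\label{eq:FB}
\partial_t u=-\nu\big[(-\Delta)^{3/4}+\sigma\,\partial_x(-\Delta)^{1/4}\big]u-\lambda\,\partial_x u^2+\sqrt{2\nu}\,(-\Delta)^{3/8}\dot W,
\end{equation}
is the large scale limit of lattice gases with nearest-neighbour transitions and fixed rates. Here $\nu>0$, $\lambda\in\R$, $\sigma=\pm1$, and $\dot W$ is a space-time white noise. A typical example consists of neutral molecules $A$, driven to the right, and ions $B,C$ which diffuse symmetrically, with the reaction $A\rightleftharpoons B+C$. Mass and charge are conserved, and \eqref{eq:FB} describes the mass fluctuations on distances $n$ and times $n^{3/2}$.

The question comes from nonlinear fluctuating hydrodynamics \cite{vB,Sp}, which classifies the modes of a one-dimensional system by the quadratic terms in their currents. A mode that is coupled to its own square should in general be in the Kardar--Parisi--Zhang (KPZ) class, with the two-point function of Pr\"ahofer and Spohn \cite{PS}. A mode that is coupled only to the square of a diffusive mode of different velocity should spread like a skew $3/2$-stable process. Both mechanisms have dynamical exponent $3/2$, so when both are present neither dominates. Spohn and Stoltz \cite{SS} and Popkov, Schmidt and Sch\"utz \cite{PSS} call this case \emph{modified KPZ}; see also \cite{PSSS}. In contrast to the KPZ and stable cases, their mode-coupling analysis gives no explicit scaling function for it. As far as we know, the limit process has not been identified for any model.

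Rigorous results cover the two mechanisms separately. The $3/2$-stable behaviour was proved for harmonic chains with conservative noise by Bernardin, Gon\c calves and Jara \cite{BGJ} and by Jara, Komorowski and Olla \cite{JKO}. There the limit is linear. Nonlinear limits with several conservation laws have been obtained when the asymmetry or anharmonicity vanishes with the scale \cite{BFS,CGMO,HO}, and they are Burgers equations with the ordinary Laplacian. Fractional Burgers equations have been derived from particle systems with long jumps \cite{Se,GJ18,CCGO}, where the fractional operator is part of the microscopic dynamics.

Our method is that of energy solutions, introduced by Gon\c calves and Jara \cite{GJ14} and given a forward-backward form by Gubinelli and Jara \cite{GuJ}. Gubinelli and Perkowski \cite{GP18} showed that for the usual Burgers equation this notion determines the law, so that compactness implies convergence. Their basic tool is the It\^o trick: adding the forward and backward It\^o formulas cancels the singular drift and leaves a bound in terms of the Dirichlet form. Their proof also uses the Cole--Hopf transformation, which does not apply to \eqref{eq:FB}. A substitute in Fock space was developed in \cite{GP20}, and Gr\"afner, Perkowski and Popat \cite{GPP} extended it to scaling-critical equations. We need a variant with a skew linear part. We include a short proof, but its mechanism is that of \cite{GP20,GPP} and of the graded sector condition \cite{KLO,HTV}.

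The obstacle at fixed rates is that the microscopic Dirichlet form is too weak. Replacing the square of the density by an average over distance $\ell$ produces an error whose variance, estimated in the usual way, is $\ell/\sqrt n$. This is useless beyond $\ell=\sqrt n$, and we must reach $\ell=\eps n$. We improve the bound to $\sqrt{\ell/n}$. The idea is that the local variance of the charge, measured on distance $\sqrt\ell$, records the local mass. But the charge is at rest, whereas the mass fluctuations travel. A mass fluctuation of wavelength $\ell$ therefore keeps the charge out of equilibrium, and the Dirichlet form of the charge detects this.

Our approach has two limitations. We work in equilibrium, and we assume that the mean charge obeys a linear heat equation exactly. Thus we do not treat every system for which modified KPZ behaviour has been predicted.

In summary, we prove convergence to \eqref{eq:FB} without tuning any parameter, and we show that the resulting two-point function differs from both classical ones. Section~\ref{sec:results} contains the definitions and results. Section~\ref{sec:additive} collects estimates for additive functionals, first of energy solutions and then of the lattice gas. The theorems are proved in Section~\ref{sec:proof}.

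\paragraph{Notation} We write $\varphi(x)=\int\check\varphi(k)e^{ikx}\dd k$, and $\cD$ is the space of real functions with $\check\varphi\in C_c^\infty(\R\setminus\{0\})$. It is dense in $L^2(\R)$. The $L^p$ norm of a random variable is $\|\cdot\|_p$, and $X_{s,t}=X_t-X_s$. The $m$-fold Wiener--It\^o integral with respect to a white noise is $W_m$. Constants in $\lesssim$ and $O(\cdot)$ may depend on the model and on fixed test functions.

\section{Energy solutions and lattice gases}\label{sec:results}

\subsection{The fractional Burgers equation}

Let $\sA$ be the Fourier multiplier with symbol $-\nu|k|^{3/2}(1-i\sigma\sgn k)$. Its adjoint is the linear operator in \eqref{eq:FB}, and its symmetric part is $\sS=-\nu(-\Delta)^{3/4}$. Both preserve $\cD$. We regularize the square of a white noise, tested against $\psi$, by
\[
Q_\eps(\psi)=W_2(q_\eps),\qquad q_\eps(x,y)=\psi(y)\,\eps^{-1}\1_{\eps<y-x\le2\eps}.
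\]
Note that $\|Q_\eps(\psi)\|_2^2=\eps^{-1}\|\psi\|_{L^2}^2$.

\begin{definition}\label{def:energy}
Let $(u_t(\varphi))_{t\ge0,\varphi\in\cD}$ be linear in $\varphi$ and $L^2$-continuous in $t$, with natural filtration $(\mathcal F_t)$. We call $u$ an \emph{energy solution} of \eqref{eq:FB} if the following hold for all $\varphi\in\cD$.
\begin{itemize}
\item[i)] Each $u_t$ is a white noise.
\item[ii)] The integrals $\cB^\eps_t(\varphi)=\int_0^tQ_\eps(\varphi')(u_r)\dd r$ converge in $L^2$ as $\eps\to0$, and the limit satisfies
\[
\|\cB_{s,t}(\varphi)-\cB^\eps_{s,t}(\varphi)\|_2^2\lesssim(t-s)\,\eps^{1/2},\qquad \eps\le1,\quad 0\le t-s\le1.
\]
\item[iii)] The increments $M_{s,t}(\varphi)$ of
\[
M_t(\varphi)=u_t(\varphi)-u_0(\varphi)-\int_0^tu_r(\sA\varphi)\dd r-\lambda\cB_t(\varphi)
\]
are independent of $\mathcal F_s$ and centered Gaussian with variance $2(t-s)\langle\varphi,-\sS\varphi\rangle$.
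\item[iv)] For every $T>0$ the process $(u_{T-t})_{t\le T}$ satisfies iii) in its own filtration, with $(\sigma,\lambda)$ replaced by $(-\sigma,-\lambda)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:unique}
Any two energy solutions of \eqref{eq:FB} have the same finite-dimensional distributions, and they are Markov processes.
\end{theorem}

The proof is in Section~\ref{sec:conv}.

\subsection{The lattice gas}

Let $\Sigma$ be a finite set, $\pi$ a strictly positive probability on $\Sigma$, and $\mu=\pi^{\otimes\Z}$. Fix linearly independent centered functions $e,v\colon\Sigma\to\R$, called mass and charge, and write $e_x=e(\eta_x)$ and $v_x=v(\eta_x)$ for $\eta\in\Sigma^\Z$. For $i=0,1$ let $L^i_x$ be the generator which changes $(\eta_x,\eta_{x+1})$ from $(a,b)$ to $(a',b')$ at a rate $r^i(a,b;a',b')\ge0$. We put $L^i=\sum_xL^i_x$ and $L=L^0+L^1$, and we assume:
\begin{itemize}
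\item[(A1)] All transitions preserve $e(a)+e(b)$ and $v(a)+v(b)$. The measure $\mu$ is reversible for each $L^0_x$ and invariant for $L^1$.
\item[(A2)] The pairs $(a,b)$ and $(b,a)$ are always connected by $r^0$-transitions. If all $r^0$-transitions preserve $f(a)+f(b)$, then $f$ is a linear combination of $1,e,v$.
\item[(A3)] The $r^1$-transitions change neither $v(a)$ nor $v(b)$, and $L^0_xv_{x+1}=v_x-v_{x+1}$.
\item[(A4)] Some permutation of $\Sigma$ preserves $\pi$, $e$ and the rates, and maps $v$ to $-v$.
\end{itemize}
Thus the drive $L^1$ acts only on neutral matter, and $Lv_x=\Delta v_x$ with the discrete Laplacian.

The product measures with marginals proportional to $\pi\exp(ae+hv)$ are also reversible for $L^0_x$ and invariant for $L^1$. We call them Gibbs measures. For a local function $w$, let $\tilde w(\alpha,\beta)$ be its expectation under the Gibbs measure in which $e$ and $v$ have means $\alpha$ and $\beta$. We have $Le_x=j_{x-1}-j_x$, where $j_x$ is $(L^0_x+L^1_x)e_{x+1}$ minus its $\mu$-mean. By (A4),
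\begin{equation}\label{eq:flux}
\tilde j_0(\alpha,\beta)=c\,\alpha+\lambda_0\,\alpha^2+\kappa\,\beta^2+O(|\alpha|^3+|\beta|^3).
\end{equation}
The modified KPZ case is $\lambda_0\ne0$, $\kappa\ne0$. Set $\chi=\E[e^2]$, $\chi_v=\E[v^2]$ and $\theta=\E[ev^2]/\chi$. By (A4), $\E[ev]=0$, and the variance of $v$ under a Gibbs measure is $\chi_v+\theta\alpha+O(\alpha^2+\beta^2)$. We will need the following Onsager relation; compare \cite{TV}.

\begin{lemma}\label{lem:onsager}
We have $\kappa=-c\,\theta\chi/(2\chi_v^2)$. The time-reversed dynamics satisfies {\rm(A1)--(A4)}, with coefficients $-c,-\lambda_0,-\kappa$.
\end{lemma}

\begin{proof}
The adjoint $L^*$ is obtained by reversing the $r^1$-transitions, so it satisfies (A1)--(A4). Let $J(a,h)$ be the mean of $j_0$ as a function of the chemical potentials. In every Gibbs measure,
\[
\partial_hJ=\sum_x\Cov(v_x,j_0)=-\sum_xx\Cov(v_x,Le_0)=-\sum_xx\Cov(\Delta v_x,e_0)=0 .
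\]
Along $a=0$ we have $\alpha=\theta\chi h^2/2+O(h^3)$ and $\beta=\chi_vh+O(h^2)$. Inserting this in \eqref{eq:flux} gives the formula for $\kappa$. Similarly $\partial_aJ=-\sum_xx\Cov(e_x,Le_0)$, which changes sign when $L$ is replaced by $L^*$.
\end{proof}

Let $\eta(s)$ be the process with generator $L$ started from $\mu$. For real $n\ge1$ define
\[
u^n_t(\varphi)=\frac1{\sqrt{\chi n}}\sum_x\varphi\Big(\frac{x-cn^{3/2}t}{n}\Big)\,e_x(n^{3/2}t).
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Assume {\rm(A1)--(A4)} and $\kappa\ne0$. As $n\to\infty$, the finite-dimensional distributions of $u^n$ converge to those of the energy solution $u$ of \eqref{eq:FB} with
\begin{equation}\label{eq:param}
\nu=\frac{\kappa^2\chi_v^2}{2\chi\sqrt{|c|}},\qquad\lambda=\lambda_0\sqrt\chi,\qquad\sigma=\sgn c .
\end{equation}
\end{theorem}

Note that $\kappa\neq0$ implies $c\theta\ne0$ by Lemma~\ref{lem:onsager}. The next result describes the scaling function.

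\begin{theorem}\label{thm:peak}
Under the same assumptions there is a measurable function $F$ with $|F|\le1$, depending only on $(\nu,\lambda,\sigma)$, such that for every Schwartz function $f$
\begin{equation}\label{eq:peak}
\lim_{t\to\infty}\ \frac1\chi\sum_xf\Big(\frac{x-ct}{t^{2/3}}\Big)\,\E[e_x(t)e_0(0)]=\int\check f(k)F(k)\,\dd k .
\end{equation}
It satisfies
\begin{equation}\label{eq:cusp}
1-\re F(k)=\nu|k|^{3/2}+O(|k|^{7/4}),\qquad k\to0 .
\end{equation}
If $\lambda_0\ne0$, then $u$ is not a Gaussian process and $F$ is not the characteristic function of a strictly stable law.
\end{theorem}

The proofs are in Sections~\ref{sec:conv} and~\ref{sec:peak}.

\begin{remark}
The Pr\"ahofer--Spohn function is a probability density with finite variance. By \eqref{eq:cusp}, no shift or dilation of it has Fourier transform $F$. So a nonzero self-coupling does not imply convergence to the KPZ fixed point. A change of the time unit multiplies $\nu$ and $\lambda$ by the same factor, and the ratio $\lambda/\nu$ remains as a parameter of the limit.
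\end{remark}

\begin{example}
Let $\Sigma=\{0,1\}^3$ record the occupations $(\eta^A,\eta^B,\eta^C)$ of three lanes. Under $L^0$, neighbouring occupations in each lane are exchanged at rate $1$, and the states $(1,0,0)$ and $(0,1,1)$ of a site turn into each other at rate $1$. Under $L^1$, each $A$-particle jumps to the right at rate $q>0$ if that place in its lane is empty. Let $\pi$ be the product measure with densities
\[
\rho_B=\rho_C=\rho\ne\tfrac12,\qquad\rho_A=\frac{\rho^2}{\rho^2+(1-\rho)^2}.
\]
Let $e$ be the centered version of $\eta^A+(\eta^B+\eta^C)/2$, and $v=\eta^B-\eta^C$. A function $f$ as in (A2) is affine in the occupations because of the exchanges, and the reaction then forces it into the span of $1,e,v$. The other assumptions are immediate. With $\chi_i=\rho_i(1-\rho_i)$ we find $\chi=\chi_A+\chi_B/2$ and
\begin{gather*}
c=\frac{q\chi_A(1-2\rho_A)}{\chi},\qquad\theta=\frac{\chi_B(1-2\rho)}{\chi},\\
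\lambda_0=\frac{q\chi_A}{2\chi^3}\Big[(1-6\chi_A)\chi-\chi_A(1-2\rho_A)^2-\frac{\chi_B}4(1-2\rho_A)(1-2\rho)\Big].
\end{gather*}
Hence $\kappa\ne0$. Moreover $\lambda_0<0$ when $\chi_A\ge1/6$. Since $\lambda_0$ is rational in $\rho$, it vanishes for at most finitely many densities.
\end{example}

\section{Additive functionals}\label{sec:additive}

\subsection{The It\^o trick for energy solutions}

Let $u$ be an energy solution, and let $\mathcal C$ be the space of polynomials $G=P(u(\varphi_1),\dots,u(\varphi_d))$ with $\varphi_i\in\cD$. It is spanned by the $W_m(\varphi^{\otimes m})$ with $\varphi\in\cD$ and $m\ge0$. Define
\[
\mathcal L_0G=\sum_i\partial_iP\,u(\sA\varphi_i)+\sum_{i,j}\partial^2_{ij}P\,\langle\varphi_i,-\sS\varphi_j\rangle,\qquad
\mathcal G_\eps G=\sum_i\partial_iP\;Q_\eps(\varphi_i').
\]
Then $\mathcal L_0W_m(f)=W_m(\sA_mf)$, where $\sA_m$ is the sum of $\sA$ acting on each variable. Define $\sS_m$ and $\cS W_m(f)=W_m(\sS_mf)$ in the same way. The space $\mathcal C$ is a core for the self-adjoint operator $\cS$, because it is dense and invariant under $e^{t\cS}$. The following adapts \cite[Proposition~3.2]{GP18}.

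\begin{proposition}\label{prop:ito}
For $G\in\mathcal C$ there is an $(\mathcal F_t)$-martingale $M^G$ such that for $s\le t$
\begin{equation}\label{eq:itoformula}
\Big\|G(u_t)-G(u_s)-\int_s^t(\mathcal L_0+\lambda\mathcal G_\eps)G(u_r)\dd r-M^G_{s,t}\Big\|_1\lesssim(1+t-s)\,\eps^{1/8}.
\end{equation}
For every $G$ in the domain of $\cS$,
\begin{equation}\label{eq:itotrick}
\Big\|\int_s^t\cS G(u_r)\dd r\Big\|_2^2\le2(t-s)\,\E[G(-\cS G)].
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{eq:itoformula} we may assume $t-s\le1$. We regard $u,M,\cB$ as vectors indexed by the $\varphi_i$. On an interval of length $h\le1$, the increment of $\cB^\eps$ has $L^2$ norm $\lesssim h\eps^{-1/2}$. Taking $\eps=h^{2/3}$ in ii) shows that the increment of $\cB$ has norm $\lesssim h^{2/3}$. The same bound holds for $\cB-\cB^\eps$ uniformly in $\eps$, as one sees by treating $\eps\le h^{2/3}$ and $\eps>h^{2/3}$ separately. Its geometric mean with ii) is
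\begin{equation}\label{eq:young}
\|(\cB-\cB^\eps)_{r,r+h}\|_2\lesssim h^{7/12}\eps^{1/8}.
\end{equation}

The increments of $N=u-M$ have $L^2$ norm $\lesssim h^{2/3}$, and all their moments are bounded by i) and iii). By interpolation, $\|N_{r,r+h}\|_p\lesssim h^{3/5}$ for some $p>2$. H\"older's inequality now gives $\|\nabla P(u_{r+h})-\nabla P(u_r)\|_2\lesssim h^{1/2}$ and
\[
G(u_{r+h})-G(u_r)=\nabla P(u_r)\cdot(M+N)_{r,r+h}+\tfrac12\nabla^2P(u_r):M_{r,r+h}^{\otimes2}+O_{L^1}(h^{11/10}).
\]
We sum over dyadic partitions of $[s,t]$. The terms containing $M$ converge to the It\^o integral $M^G_{s,t}$ and the It\^o correction. If $\cB$ is replaced by $\cB^\eps$, the terms containing $N$ converge to ordinary integrals. The error of this replacement is a multiple of $\sum_r\nabla P(u_r)\cdot(\cB-\cB^\eps)_{r,r+h}$. By \eqref{eq:young}, it changes by $O(2^{-l/12}\eps^{1/8})$ in $L^1$ between the $l$-th partition and the next, and it is $O(\eps^{1/8})$ for the trivial partition. This proves \eqref{eq:itoformula}.

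Now add \eqref{eq:itoformula} for $u$ and for the reversed process. The boundary terms and the terms with $\mathcal G_\eps$ cancel. So $-2\int_s^t\cS G(u_r)\dd r$ is the sum of two martingale increments, each of variance $2(t-s)\E[G(-\cS G)]$. This proves \eqref{eq:itotrick} on $\mathcal C$, and hence on the domain of $\cS$.
\end{proof}

\subsection{Gaussian analysis}

Let $\mathcal H_m$ be the space of real symmetric functions in $H^{3/4}(\R^m)$, with $\mathcal H_0=\R$. We write
\[
(f,g)=\frac1{m!}\int fg,\qquad[f]^2=(f,-\sS_mf).
\]
Then $(f,-\sA_mf)=[f]^2$ and $|(g,\sA_mf)|\le\sqrt2\,[f][g]$. For $f\in\mathcal H_m$ and $g\in\mathcal H_{m+1}$ with $m\ge1$, put
\[
\bb(f,g)=\frac1{(m-1)!}\int_{\R\times\R^{m-1}}\partial_xf(x,y)\,g(x,x,y)\,\dd x\,\dd y ,
\]
and put $\bb=0$ for $m\le0$. This is defined by continuity through the estimate
\begin{equation}\label{eq:sector}
|\bb(f,g)|\lesssim\sqrt m\,[f]\,[g],
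\end{equation}
which is uniform in $m$. To see it, note that $\int(|q|^{3/2}+|p-q|^{3/2})^{-1}\dd q=C|p|^{-1/2}$. By the Cauchy--Schwarz inequality in Fourier variables, the integral in $\bb$ is therefore at most a constant times
\[
\Big(\int|p_1|^{3/2}|\check f|^2\Big)^{1/2}\Big(\int|p_1|^{3/2}|\check g|^2\Big)^{1/2},
\]
with Plancherel normalization. By symmetry the two integrals are $(m-1)!\,[f]^2/\nu$ and $m!\,[g]^2/\nu$.

Let $z>0$, and let $(g^0_m)$ be symmetric kernels with $\sum_m(g^0_m,g^0_m)<\infty$. We consider the hierarchy
\begin{equation}\label{eq:hier}
(g_m,(z-\sA_m)f)-\lambda\bb(f,g_{m+1})+\lambda\bb(g_{m-1},f)=(g^0_m,f),\qquad f\in\mathcal H_m,\ m\ge0 .
\end{equation}
A solution has \emph{finite energy} if $\sum_m\big((g_m,g_m)+[g_m]^2\big)<\infty$.

\begin{lemma}\label{lem:identity}
Every finite energy solution of \eqref{eq:hier} satisfies
\[
\sum_m\big(z(g_m,g_m)+[g_m]^2\big)=\sum_m(g_m^0,g_m).
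\]
In particular, there is at most one such solution.
\end{lemma}

\begin{proof}
Take $f=g_m$ and sum over $m\le M$. The terms with $\bb$ telescope to $-\lambda\bb(g_M,g_{M+1})$. By \eqref{eq:sector}, $\sum_MM^{-1/2}|\bb(g_M,g_{M+1})|<\infty$. Hence this term tends to zero along a subsequence.
\end{proof}

The kernels of a square integrable function $H$ of white noise are the symmetric functions $g_m$ defined by $\E[HW_m(f)]=\int g_mf$.

\begin{lemma}\label{lem:resolvent}
Let $u$ be an energy solution and $\Xi\in L^2(\mathcal F_s)$. Define $H^0$ and $H$ by
\[
\E[H^0G]=\E[\Xi\,G(u_s)],\qquad\E[HG]=\int_0^\infty e^{-zt}\,\E[\Xi\,G(u_{s+t})]\,\dd t .
\]
Then the kernels $(g_m)$ of $H$ form a finite energy solution of \eqref{eq:hier}, with $(g_m^0)$ the kernels of $H^0$.
\end{lemma}

\begin{proof}
Clearly $\|H\|_2\le\|\Xi\|_2/z$. Integration by parts in $t$ and \eqref{eq:itotrick} give
\[
|\E[H\,\cS G]|^2\lesssim z^{-1}\|\Xi\|_2^2\,\E[G(-\cS G)].
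\]
Thus $\sum_m[g_m]^2\lesssim\|\Xi\|_2^2/z$, and the energy is finite. By these bounds and \eqref{eq:sector}, it suffices to prove \eqref{eq:hier} for bounded $\Xi$ and for $f=\varphi^{\otimes m}$ with $\varphi\in\cD$.

For $G=W_m(f)$, the Laplace transform of \eqref{eq:itoformula} gives
\[
\E[H(z-\mathcal L_0)G]-\lambda\lim_{\eps\to0}\E[H\,\mathcal G_\eps G]=\E[H^0G].
\]
Expand $\mathcal G_\eps G=mW_{m-1}(\varphi^{\otimes(m-1)})\,Q_\eps(\varphi')$ by the product formula for Wiener--It\^o integrals. The term without contraction contributes $m!\,\bb(f,g_{m+1})$ in the limit, because functions in $H^{3/4}$ have traces on hyperplanes which are continuous under translation. The single contraction contributes
\[
m(m-1)\int g_{m-1}(x,y)\,(\varphi^2)'(x)\,\varphi^{\otimes(m-2)}(y)\,\dd x\,\dd y=-m!\,\bb(g_{m-1},f).
\]
The double contraction has a factor which converges to $\int\varphi'\varphi^2=0$.
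\end{proof}

\subsection{The Kipnis--Varadhan inequality for the lattice gas}\label{sec:KV}

Let $\tau_y$ be the shift, with $\tau_ye_x=e_{x+y}$. For a local function $w$ and $f\colon\Z\to\R$ write $w(f)=\sum_yf(y)\tau_yw$. A \emph{weight} is a family $\psi_s\colon\Z\to\R$ with $\sup_s\sum_y\psi_s(y)^2\lesssim n$. The main example, for a Schwartz function $\psi$ and an arbitrary shift $x_n\in\R$, is
\begin{equation}\label{eq:weight}
\psi_s(y)=\psi\big((y-cs-x_n)/n\big).
\end{equation}
For $t\le1$ we study
\[
I_t^\psi(w)=n^{-3/2}\int_0^{n^{3/2}t}w(\psi_s)(\eta(s))\,\dd s ,
\]
and we drop the indices when they are clear.

Let $\Pi_x$ be the conditional expectation given the configuration outside $\{x,x+1\}$ and the communicating class of $(\eta_x,\eta_{x+1})$ under $r^0$. We call $G$ \emph{balanced at $x$} if $\Pi_xG=0$. Examples are $L^0_xG'$ for any $G'$ and, by (A2), any function which is odd under the exchange of $\eta_x$ and $\eta_{x+1}$. Multiplication by a function of the other sites preserves this property. Balanced functions have mean zero under all Gibbs measures.

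A \emph{decomposition} of $w$ is a representation $w=\sum_xG_x$ with $G_x$ balanced at $x$. Its \emph{cost} is $\sum_x\|G_x\|_2^2$. Since $\E[G(-LG)]\gtrsim\sum_x\|G-\Pi_xG\|_2^2$, the cost bounds, up to a constant,
\[
\|w\|_{-1}^2=\sup_{G\text{ local}}\big\{2\E[wG]-\E[G(-LG)]\big\}.
\]
We use the Kipnis--Varadhan inequality for stationary, not necessarily reversible, Markov processes:
\begin{equation}\label{eq:KV}
\Big\|\int_0^Tw_s(\eta(s))\,\dd s\Big\|_2^2\lesssim\int_0^T\|w_s\|_{-1}^2\,\dd s .
\end{equation}
It is the microscopic form of the It\^o trick; see \cite[Lemma~2.4]{KLO}, \cite[Lemma~4.3]{CLO} and \cite[Corollary~3.5]{GP18}.

A \emph{leg} is a centered function of one site, and a \emph{monomial} of degree $d\ge1$ is a product of legs at $d$ distinct sites. Centered local functions are sums of monomials, and monomials on different sets of sites are orthogonal. We call a function, or a decomposition, \emph{pinned} if there is an $i$ such that in all its monomials the $i$-th leg from the left lies within a bounded distance of the origin. The same word is used if this holds counting from the right, for decompositions with boundedly many terms, and for sums of boundedly many pinned objects.

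A given set of sites occurs in only boundedly many translates of a pinned function. Likewise, at a given bond, it occurs in only boundedly many translates of a pinned decomposition. Therefore:
\begin{itemize}
\item if $w$ is pinned, then $\|w(f)\|_2^2\lesssim\|w\|_2^2\sum f^2$;
\item if $w$ has a pinned decomposition of cost $K$, then $w(f)$ has a decomposition of cost $\lesssim K\sum f^2$.
\end{itemize}
The Cauchy--Schwarz inequality and \eqref{eq:KV} give, in these two cases respectively,
\begin{align}
\|I(w)\|_2^2&\lesssim t^2\,n\,\|w\|_2^2,\label{eq:trivial}\\
\|I(w)\|_2^2&\lesssim t\,n^{-1/2}K .\label{eq:flow}
\end{align}

Following \cite{GJS}, we use one-sided averages. Let $\iota_\ell=\ell^{-1}\1_{[-2\ell,-\ell)}$ for integers $\ell\ge1$. For a leg $\xi$, the difference $\xi_{-1}-\xi(\iota_\ell)$ is a sum of $O(\ell)$ gradients $\xi_{x+1}-\xi_x$ on negative sites, with coefficients bounded by $1$. So we can \emph{average a leg} at cost $O(\ell)$, and the result has variance $O(1/\ell)$. We say that a local function $w$ has \emph{order} $d$ if $\tilde w(\alpha,\beta)=O(|\alpha|^d+|\beta|^d)$.

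\begin{lemma}\label{lem:local}
Let $w$ be a fixed local function.
\begin{itemize}
\item[a)] If $w$ has order $2$, then for every $\ell$ we can write $w=w'+w''$ as follows. The function $w'$ has a pinned decomposition of cost $O(\ell)$. The function $w''$ is a sum of boundedly many terms $\xi(\iota_\ell)\,w_0$, with fixed legs $\xi$ and fixed monomials $w_0$ on nonnegative sites. The mirror image statement also holds. In particular, $\|I(w)\|_2^2\lesssim n^{1/4}$.
\item[b)] If $w$ has order $3$, then $\|I(w)\|_2\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $w\sim\bar w$ if $w-\bar w$ is a finite sum of balanced local functions. Then $w$ and $\bar w$ have the same Gibbs expectations. By successive exchanges, a monomial is equivalent to any placement of its legs on distinct sites.

We claim that for a leg $r$ orthogonal to $e$ and $v$, the function $r_0$ is the sum of a function of $(\eta_0,\eta_1)$ balanced at $0$ and of monomials of degree two on $\{0,1\}$. Indeed, write a balanced function of $(\eta_0,\eta_1)$ as $G=\xi_0+\xi'_1+G^{(2)}$, with $G^{(2)}$ of degree two. A leg $f$ is orthogonal to all the resulting sums $\xi+\xi'$ exactly when $f_0+f_1$ is orthogonal to all such $G$. By (A2), this means that $f$ is in the span of $e$ and $v$. Hence $r=\xi+\xi'$ for some $G$, and $r_0=G+(\xi'_0-\xi'_1)-G^{(2)}$.

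We apply the claim first to monomials of degree one, and then to monomials of degree two whose other leg is placed at $-1$. This shows that every local $w$ satisfies
\[
w\sim b_0+b_1e_0+b_2v_0+b_3e_{-1}e_0+b_4e_{-1}v_0+b_5v_{-1}v_0+(\text{monomials of degree}\ge3).
\]
A monomial of degree $d$ has order $d$. So $b_0=b_1=b_2=0$ in case a), and all $b_i$ vanish in case b).

For a), place one leg of each monomial at $-1$ and the others on nonnegative sites, and average the first leg. The bound on $I(w)$ follows from \eqref{eq:trivial} and \eqref{eq:flow} with $\ell\simeq n^{3/4}$.

For b), take a monomial of degree at least three on consecutive sites. Average its left leg to the left over distance $\ell_1$, and then its right leg to the right over distance $\ell_2$. The costs are $O(\ell_1)$ and $O(\ell_2/\ell_1)$, and the remainder has variance $O(1/(\ell_1\ell_2))$. Everything is pinned by the second leg from the left. Hence
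\[
\|I(w)\|_2^2\lesssim n^{-1/2}(\ell_1+\ell_2/\ell_1)+n/(\ell_1\ell_2).
\]
Choose $\ell_1\simeq n^{2/5}$ and $\ell_2\simeq n^{4/5}$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Convergence to the Burgers equation}\label{sec:conv}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
By Lemmas~\ref{lem:identity} and~\ref{lem:resolvent}, the Laplace transform of the continuous function $t\mapsto\E[\Xi\,G(u_{s+t})]$ is determined by $H^0$, that is, by $\E[\Xi\mid u_s]$. The same is then true of the function itself, and this is the Markov property. Moreover, the dependence on $H^0$ is the same for every energy solution. Induction on the number of time points, starting from i), gives uniqueness.
\end{proof}

We now assume the hypotheses of Theorem~\ref{thm:main}. All weights from here on are of the form \eqref{eq:weight} unless stated otherwise, and $u^n$ may be shifted by $x_n$ accordingly. Let
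\[
\Gamma_x=\sum_{a',b'}r^0(\eta_x,\eta_{x+1};a',b')\,\big(v(b')-v_{x+1}\big)^2,\qquad V=v_0^2-\tfrac12\Gamma_0 .
\]
By reversibility and (A3), the mean of $\Gamma_0$ under a Gibbs measure is twice the variance of $v$. So $\tilde V(\alpha,\beta)=\beta^2$, and $\Gamma_0-2\chi_v-2\theta e_0$ has order $2$.

The two quadratic terms in \eqref{eq:flux} are handled by the following lemmas, which are proved in Section~\ref{sec:lemmas}. The first is the Boltzmann--Gibbs principle on the time scale $n^{3/2}$.

\begin{lemma}\label{lem:BG}
For $\psi\in\cD$ and $t,\eps\in(0,1]$,
\[
\limsup_{n\to\infty}\big\|I_t^\psi\big(e_{-1}e_0-e(\iota_{\lceil\eps n\rceil})\,e_0\big)\big\|_2^2\lesssim t\,\eps^{1/2}.
\]
\end{lemma}

\begin{lemma}\label{lem:charge}
For $\varphi\in\cD$ there are martingales $M^n$ with jumps of size $O(1/n)$, whose predictable quadratic variation at time $t$ converges in $L^1$ to $2t\langle\varphi,-\sS\varphi\rangle$, such that
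\[
\frac{\kappa}{\sqrt\chi}\,I_t^{\varphi'}(V)=\int_0^tu^n_r(\sA\varphi)\,\dd r+M^n_t+o_{L^2}(1).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varphi\in\cD$. Summation by parts gives
\[
(\partial_s+L)\,n^{-1/2}e(\varphi_s)=n^{-3/2}(j_0-ce_0)\big((\varphi')_s\big)+O_{L^2}(n^{-2}).
\]
The Dynkin martingale of $n^{-1/2}e(\varphi_s)$ has variance $O(n^{-1/2})$ at time $n^{3/2}$. By \eqref{eq:flux}, the function $j_0-ce_0-\lambda_0e_{-1}e_0-\kappa V$ has order $3$. Lemmas~\ref{lem:local} and~\ref{lem:charge} therefore give, for $t\le1$,
\begin{equation}\label{eq:decomp}
u^n_t(\varphi)-u^n_0(\varphi)=\int_0^tu^n_r(\sA\varphi)\,\dd r+\frac\lambda\chi\,I^{\varphi'}_t(e_{-1}e_0)+M^n_t+o_{L^2}(1).
\end{equation}
Since shifts are allowed, the same holds on every time interval of length at most one. Lemma~\ref{lem:BG} with $\eps=(t-s)^{2/3}$, together with \eqref{eq:trivial}, yields
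\[
\limsup_n\|u^n_t(\varphi)-u^n_s(\varphi)\|_2\lesssim|t-s|^{1/2}.
\]
Each $u^n_t$ converges in law to white noise, with all moments bounded. A diagonal argument over countable dense sets of times and test functions shows that every sequence has a subsequence along which the finite-dimensional distributions converge. The limit $u$ is $L^2$-continuous and satisfies i).

Next,
\[
\chi^{-1}I_t^{\varphi'}\big(e(\iota_{\lceil\eps n\rceil})\,e_0\big)\longrightarrow\cB^\eps_t(\varphi)
\]
in law, jointly with $u^n$. To see this, approximate $q_\eps$ in $L^2(\R^2)$ by finite sums of tensor products from $\cD$. This approximates the integrand in $L^2$, uniformly for large $n$, by sums of terms $u^n_r(\phi)u^n_r(\phi')-\langle\phi,\phi'\rangle$; the diagonal terms vanish by the law of large numbers. Then approximate the time integral by Riemann sums, using the continuity estimate above. The linear term in \eqref{eq:decomp} is treated in the same way.

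By Lemma~\ref{lem:BG} and Fatou's lemma, $\|\cB^\eps_{s,t}-\cB^{\eps'}_{s,t}\|_2^2\lesssim(t-s)\eps^{1/2}$ for $\eps'\le\eps$. This proves ii). Lemma~\ref{lem:BG} and \eqref{eq:decomp} also show that the increments of $M^n$ converge, jointly with $u^n$, to those of $M(\varphi)$. By Lemma~\ref{lem:charge} and the martingale central limit theorem, they are asymptotically Gaussian with the required variance and independent of the past. This proves iii).

Finally, $u^n_{T-t}$ is the shifted fluctuation field of the reversed lattice gas. By Lemma~\ref{lem:onsager} its parameters are $(\nu,-\lambda,-\sigma)$, so the same argument proves iv). Every limit point is thus an energy solution, and Theorem~\ref{thm:unique} completes the proof.
\end{proof}

\subsection{The two-point function}\label{sec:peak}

\begin{proof}[Proof of Theorem~\ref{thm:peak}]
Define contractions $T_t$ on $L^2(\R)$ by $\langle\psi,T_t\varphi\rangle=\E[u_0(\psi)u_t(\varphi)]$. They commute with translations, so they are Fourier multipliers. The identity $u^{Rn}_t(\varphi)=u^n_{R^{3/2}t}(R^{-1/2}\varphi(\cdot/R))$ shows that $u$ is scale invariant. Hence the symbol of $T_t$ is $F(t^{2/3}k)$ for some $F$ with $|F|\le1$.

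Every $f\in\cD$ has the form $f(x)=\int\psi(y)\varphi(x+y)\dd y$ with $\psi,\varphi\in\cD$. For large $n=t^{2/3}$, Poisson summation identifies the expression under the limit in \eqref{eq:peak} with $\E[u^n_0(\psi)u^n_1(\varphi)]$. This converges by Theorem~\ref{thm:main} and uniform integrability. The Fourier series of $\chi^{-1}\E[e_x(t)e_0(0)]$ is bounded by $1$, so \eqref{eq:peak} extends to all Schwartz functions by approximating $\check f$ in $L^1$.

Put $G=(1-\cS)^{-1}Q_\eps(\varphi')$. By \eqref{eq:itotrick},
\[
\|\cB^\eps_1(\varphi)\|_2^2\lesssim\E[G(1-\cS)G]\lesssim\int\frac{|k_1+k_2|^2\,|\check\varphi(k_1+k_2)|^2}{1+|k_1|^{3/2}+|k_2|^{3/2}}\,\dd k_1\dd k_2\lesssim\|\varphi'\|_{L^2}^2,
\]
with constants independent of $\eps$ and $\varphi$. So iii) gives
\[
\Big|\,\|u_1(\varphi)-u_0(\varphi)\|_2-\sqrt{2\langle\varphi,-\sS\varphi\rangle}\,\Big|\le\|\sA\varphi\|_{L^2}+C\|\varphi'\|_{L^2}.
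\]
Concentrating $\check\varphi$ near $\pm k$, we obtain for almost every $k$
\[
\Big|\sqrt{2-2\re F(k)}-\sqrt{2\nu}\,|k|^{3/4}\Big|\lesssim|k|^{3/2}+|k|.
\]
After changing $F$ on a null set, this gives \eqref{eq:cusp}.

Now let $\lambda\neq0$, and apply Lemma~\ref{lem:resolvent} with $s=0$ and $\Xi=u_0(\psi)$, where $0\ne\psi\in\cD$. We claim that the kernels $g_m$ with $m\ge2$ cannot all vanish. If they did, \eqref{eq:hier} for $m=2$ would give $\bb(g_1,f)=0$ for all $f$. Then $g_1'=0$, so $g_1=0$, which contradicts \eqref{eq:hier} for $m=1$.

If $u$ were Gaussian, $\E[\Xi\mid u_t]$ would be linear in $u_t$, and these kernels would vanish. If $F$ were strictly stable, then \eqref{eq:cusp} would force the index $3/2$. We would have $T_t=e^{t\tilde\sA}$ for a multiplier $\tilde\sA$ with symmetric part $\sS$. Then $g_1=(z-\tilde\sA^*)^{-1}\psi$, and so $(\psi,g_1)=z(g_1,g_1)+[g_1]^2$. By Lemma~\ref{lem:identity}, the other kernels would again vanish.
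\end{proof}

\subsection{The two quadratic terms}\label{sec:lemmas}

Both proofs use quadratic forms in the charge. Let $K$ be a symmetric kernel and $Z=\sum_{x,x'}K(x,x')v_xv_{x'}$. A transition on $\{x,x+1\}$ which increases $v_{x+1}$ by $d$ changes $Z$ by
\begin{equation}\label{eq:jump}
2d\sum_{x'}\nabla_1K(x,x')\,v_{x'}+d^2\,\nabla_1\nabla_2K(x,x),
\end{equation}
where $\nabla_i$ is the forward difference in the $i$-th variable. By (A3), $L^1Z=0$ and
\begin{equation}\label{eq:LZ}
LZ=\sum_{x,x'}(\Delta_1+\Delta_2)K(x,x')\,v_xv_{x'}+\sum_x\nabla_1\nabla_2K(x,x)\,\Gamma_x .
\end{equation}

\subsubsection{Proof of Lemma~\ref{lem:BG}}

Let $\ell_0$ be a large constant. For $\ell_0\le\ell\le n$ and $\ell\le\ell'\le2\ell$, put $\delta=\iota_\ell-\iota_{\ell'}$. We will show that
\begin{equation}\label{eq:step}
\|I(e(\delta)\,e_0)\|_2^2\lesssim t\,(\ell/n)^{1/2}+n^{-2}\ell^{3/2}.
\end{equation}
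This implies the lemma by the multiscale argument of \cite{GJ14}. Indeed, replacing $e_{-1}$ by $e(\iota_{\ell_0})$ has bounded cost. Summing the square roots of \eqref{eq:step} over dyadic scales from $\ell_0$ to $\lceil\eps n\rceil$ gives $O(t^{1/2}\eps^{1/4}+n^{-1/4})$.

\emph{Step 1: the test function.} Write $\delta(x)=g(x-1)-g(x)$, where $|g|\le1$ and $g$ is supported in $[-4\ell,-\ell)$. Then $\sum g^2\lesssim\ell$ and $\sum\delta^2\lesssim1/\ell$, and $w(\delta)=(\tau_1w-w)(g)$ for every $w$. Let $b=\lceil\sqrt\ell\,\rceil$. Choose an even function $\gamma$ on $\Z$, supported in $[-b,b]$, with
\[
\gamma(0)=1,\qquad|\nabla\gamma|\lesssim1/b,\qquad\sum_{x\ge1}\gamma(x)=0 .
\]
Our measurement of the local charge variance is
\[
\zeta=v_0\,v(\gamma)-\chi_v=\theta e_0+\zeta^\circ+\zeta',\qquad\zeta^\circ=v_0^2-\chi_v-\theta e_0,\qquad\zeta'=v_0\sum_{x\ne0}\gamma(x)v_x .
\]
Here $\zeta^\circ$ has order $2$, and $\|\zeta'\|_2^2\lesssim b$. On each side of the origin, summation by parts expresses the sum in $\zeta'$ through $O(b)$ gradients of $v$ with coefficients $O(b)$. So $\zeta'$ has a pinned decomposition of cost $O(b^3)$.

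Set
\[
Z=\zeta(g),\qquad X_s=(Ze_0)(\psi_s).
\]
The function $Z$ depends only on sites to the left of $-\ell/2$, and
\[
\|Z\|_2^2\lesssim\ell b,\qquad\tau_1Z-Z=\zeta(\delta),\qquad\|\zeta(\delta)\|_2^2\lesssim b/\ell .
\]
Its symmetrized kernel has gradient $O(1/b)$ and is supported within distance $b$ of the diagonal. By \eqref{eq:jump}, the jump of $Z$ at each of the $O(\ell)$ relevant bonds has second moment $O(1/b)$. In particular, $LZ=\sum_xL^0_xZ$ is a decomposition of cost $O(\ell/b)$.

No transition affects both $Z$ and $e_0$. Summation by parts therefore gives
\begin{equation}\label{eq:LX}
(\partial_s+L)X_s=(e_0\,LZ)(\psi_s)+(\zeta(\delta)\,j_0)(\psi_s)+(Ze_0)(\partial_s\psi_s)+(\tau_1Z\cdot j_0)(\nabla\psi_s).
\end{equation}
The second term contains the quantity we want, because
\begin{equation}\label{eq:split}
\zeta(\delta)\,j_0=c\theta\,e(\delta)\,e_0+\theta\,e(\delta)(j_0-ce_0)+\zeta^\circ(\delta)\,j_0+\zeta'(\delta)\,j_0,
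\end{equation}
and $c\theta\ne0$. It remains to bound all the other terms and the time integral of the left hand side of \eqref{eq:LX}.

\emph{Step 2: the left hand side.} By Dynkin's formula, its integral is an increment of $X$ minus a martingale. We have $n^{-3}\|X_s\|_2^2\lesssim n^{-2}\ell b$, which is the last term in \eqref{eq:step}.

A transition on $\{x,x+1\}$ changes $X_s$ in two ways. First, it changes the factors $\tau_yZ$ for $y>x+1$. These contributions are orthogonal, thanks to the factor $e_y$, and they add $O(n\ell/b)$ to the expected quadratic variation per unit time. Second, it changes $e_x$ and $e_{x+1}$ by opposite amounts, which gives a bounded multiple of
\[
\psi_s(x+1)\,\tau_{x+1}Z-\psi_s(x)\,\tau_xZ .
\]
This adds $O(nb/\ell+\ell b/n)=O(n)$. After multiplication by $n^{-3/2}$, the martingale at time $n^{3/2}t$ therefore has variance $O(t(\ell/n)^{1/2})$.

\emph{Step 3: the terms with weight $\psi_s$.} By \eqref{eq:flow}, it suffices to find pinned decompositions of cost $O(\sqrt\ell)$. A decomposition on sites far to the left of the origin becomes pinned when multiplied by $e_0$ or $j_0$. So $e_0LZ$ has cost $O(\ell/b)$ and $\zeta'(\delta)j_0$ has cost $O(b^3/\ell)$. Both are $O(\sqrt\ell)$, and this is the reason for our choice of $b$.

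For $\zeta^\circ(\delta)j_0$, write $\zeta^\circ=w'+w''$ as in Lemma~\ref{lem:local}. Then $w'(\delta)$ has cost $O(\ell\sum\delta^2)=O(1)$. For a term $\xi(\iota_\ell)w_0$ of $w''$,
\[
(\tau_1-1)\big(\xi(\iota_\ell)w_0\big)=\tau_1\xi(\iota_\ell)\cdot(\tau_1w_0-w_0)+\sum_x\iota_\ell(x)(\xi_{x+1}-\xi_x)\,w_0 .
\]
This has a pinned decomposition of cost $O(1/\ell)$, since $\tau_1w_0\sim w_0$. Hence $w''(\delta)=(\tau_1w''-w'')(g)$ also has cost $O(1)$. Both decompositions live to the left of $-\ell/2$.

For $e(\delta)(j_0-ce_0)$, apply the mirror version of Lemma~\ref{lem:local} to write $j_0-ce_0=w'+w''$. Since $\|e(\delta)\|_2^2\lesssim1/\ell$, the product $e(\delta)w'$ has cost $O(1)$. Since $e(\delta)=\sum_xg(x)(e_{x+1}-e_x)$ and $\|w''\|_2^2\lesssim1/\ell$, the product $e(\delta)w''$ has cost $O(1)$. Both decompositions are pinned by the second leg from the left.

\emph{Step 4: the last two terms of \eqref{eq:LX}.} The families $n\partial_s\psi_s$ and $n\nabla\psi_s$ are weights. Split $Z=\zeta'(g)+(v_0^2-\chi_v)(g)$, and split $\tau_1Z$ in the same way. By \eqref{eq:flow}, the first part contributes $O(n^{-2}\cdot tn^{-1/2}\ell b^3)$ to the variance. By \eqref{eq:trivial}, the second contributes $O(n^{-2}\cdot t^2n\ell)$. Both are $O(t(\ell/n)^{1/2})$ because $\ell\le n$. This proves \eqref{eq:step}. \qed

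\subsubsection{Proof of Lemma~\ref{lem:charge}}

We use a quadratic corrector, as Bernardin, Gon\c calves and Jara \cite{BGJ} did for the harmonic chain. We omit the shift $x_n$, which only adds a phase.

For $k$ in the support of $\check\varphi$ and large $n$, let $\omega=\omega_n(k)$ be the root near zero with positive real part of
\[
4\cos(k/2n)\cosh\omega=4+ick/n .
\]
Then $\sqrt n\,\omega=\sqrt{ick/2}+O(1/n)$, and this expansion can be differentiated in $k$. The function
\[
E_k(x,x')=\exp\big(ik(x+x')/2n-\omega|x-x'|\big)
\]
satisfies
\begin{align*}
(\Delta_1+\Delta_2-ick/n)E_k(x,x')&=-4\cos(k/2n)\sinh\omega\;e^{ikx/n}\,\1_{x=x'},\\
\nabla_1\nabla_2E_k(x,x)&=2e^{ik/2n}\big(\cos(k/2n)-e^{-\omega}\big)\,e^{ikx/n}.
\end{align*}
The coefficients on the right are $-4\omega+O(n^{-3/2})$ and $2\omega-\omega^2+O(n^{-3/2})$. Define
\[
K_s=\frac1{\sqrt n}\int\check\varphi(k)\,\frac{ik\kappa}{4n\omega}\,e^{-icks/n}E_k\,\dd k,\qquad Y_s=\sum_{x,x'}K_s(x,x')\big(v_xv_{x'}-\chi_v\1_{x=x'}\big).
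\]
The kernel $K_s$ is real and symmetric. Integration by parts in $k$ gives, for some $c'>0$,
\begin{equation}\label{eq:Kbound}
|K_s(x,x')|+\sqrt n\,|\nabla_1K_s(x,x')|\lesssim\frac1n\Big(1+\frac{|x-cs|}n\Big)^{-2}e^{-c'|x-x'|/\sqrt n}.
\end{equation}
In particular, $\|Y_s\|_2^2\lesssim n^{-1/2}$.

By \eqref{eq:LZ}, and since $(\partial_s+L)Y_s$ is centered,
\[
(\partial_s+L)Y_s=\frac1{\sqrt n}\sum_x\int\check\varphi(k)\,\frac{ik\kappa}{4n\omega}\,e^{ik(x-cs)/n}\Big[-4\omega\,\tau_xV-\omega^2(\Gamma_x-2\chi_v)\Big]\dd k+O_{L^2}(n^{-2}).
\]
Lemma~\ref{lem:onsager} and \eqref{eq:param} give
\[
-\frac{\theta\kappa}2\,ik\sqrt{ick/2}=\frac{\kappa^2\chi_v^2}{\sqrt2\,c^2\chi}\,(ick)^{3/2}=-\nu|k|^{3/2}(1-i\sigma\sgn k),
\]
which is the symbol of $\sA$. Therefore
\[
(\partial_s+L)Y_s=-\kappa\,n^{-3/2}\,V\big((\varphi')_s\big)+\frac{n^{-2}}{2\theta}\,(\Gamma_0-2\chi_v)\big((\sA\varphi)_s\big)+O_{L^2}(n^{-2}).
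\]
The function $\Gamma_0-2\chi_v-2\theta e_0$ has order $2$. By Lemma~\ref{lem:local}, replacing $\Gamma_0-2\chi_v$ by $2\theta e_0$ changes the time integral by $O(n^{-3/8})$ in $L^2$. Dynkin's formula now gives the identity in the lemma, with $M^n_t$ equal to $\chi^{-1/2}$ times the martingale part of $Y$ at time $n^{3/2}t$.

By \eqref{eq:jump} and \eqref{eq:Kbound}, the jumps are $O(1/n)$. Let
\[
H_x=\sum_{x'\ne x,x+1}\nabla_1K_s(x,x')\,v_{x'} .
\]
Then $\|H_x\|_4\lesssim n^{-5/4}(1+|x-cs|/n)^{-2}$. The predictable quadratic variation of $Y$ grows at rate
\[
4\sum_x\Gamma_xH_x^2+O_{L^1}(n^{-7/4}).
\]
Truncating the sum in $H_x$ at distance $n^{2/3}$ causes an error smaller than any power of $n$. After the truncation the summands have range of dependence $O(n^{2/3})$. So $n^{3/2}\sum_x\Gamma_xH_x^2$ has variance $O(n^{-1/3})$, uniformly in $s$.

It remains to compute the mean. The variable $\Gamma_x$ has mean $2\chi_v$ and is independent of $H_x$. Moreover,
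\[
\sum_{r\in\Z}e^{-2|r|\re\omega}=(1+o(1))\,\frac{2\sqrt n}{\sqrt{|ck|}} .
\]
Parseval's identity in $x$, at fixed $x-x'$, thus gives
\[
4n^{3/2}\sum_x\E[\Gamma_xH_x^2]\longrightarrow8\chi_v^2\cdot2\pi\int|\check\varphi(k)|^2\,\frac{\kappa^2|k|^{3/2}}{8\sqrt{|c|}}\,\dd k=2\chi\,\langle\varphi,-\sS\varphi\rangle ,
\]
uniformly in $s$. Integrating over time and dividing by $\chi$ completes the proof. \qed

\end{document}
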